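# How short can a panel be? Sharp limits for censored quantile regression with subject effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quantile regression for $N$ subjects observed $T$ times each. Subject effects may be related to the covariates, errors may be heteroscedastic, and responses may be censored at a detection limit. Suppose the error densities are $s$-Hölder near the target quantile. When observations are i.i.d. within subjects, we prove that the minimax error for the slope has order
$$(NT)^{-1/2}+\big[T\min\{T,\log NT\}\big]^{-(s+1)/2}$$
for all $N\ge1$ and $T\ge2$. Centred normal inference at rate $\sqrt{NT}$ is possible if and only if $N=o(T^s\log^{s+1}T)$. A new rank score attains this boundary, also under serial dependence, and gives a chi-squared test that needs no density estimate. For fixed $T$, the largest diameter of the identified set has order $T^{-s-1}$.

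## 1. Introduction

Wang and Fygenson (2009) developed a rank score test for censored quantile regression in longitudinal studies, where many subjects are measured a few times each. They absorb the subject effects into an error that must satisfy the quantile restriction given the covariates. Their test assumes a common error law and exchangeable dependence, and they raise heteroscedasticity and general dependence as extensions.

When subject effects may be related to the covariates, the standard model is that of Koenker (2004), with one intercept per subject. Estimating these intercepts biases the slope. The central question about this model is how large $T$ must be, relative to $N$, for valid inference.

**Previous results.** The best general sufficient conditions for centred $\sqrt{NT}$ inference are listed below. All earlier entries concern uncensored responses.

| Work | Within-subject sampling | Condition |
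|---|---|---|
| Kato, Galvao and Montes-Rojas (2012) | i.i.d. or mixing | $N^2\log^3N=o(T)$ |
| Galvao and Kato (2016) | serially dependent | $N\asymp T$ |
| Galvao, Gu and Volgushev (2020) | i.i.d.; mixing | $N\log^2T=o(T)$; $N\log^4T=o(T)$ |
| Arellano, Higgins and Weidner (2026) | i.i.d. | $N=o(T^3)$, with five density derivatives |
| Chiang and Wu (2026) | i.i.d. | $N=o(T^s)$, for $1<s\le2$ and $s=3$ |
| Chiang and Wu (2026) | serially dependent | $N=O(T)$ |
| **This paper, with censoring** | **i.i.d. or geometrically mixing** | **$N=o(T^s\log^{s+1}T)$, for every $s>0$** |

Galvao, Lamarche and Lima (2013) treat censoring as $N$ and $T$ grow jointly. Special structure, such as errors independent of the covariates, can remove the problem altogether (see Honoré, 1992). For fixed $T$, Rosen (2012) and Khan and Tamer (2026) study partial identification under different assumptions. I know of no earlier minimax rate for this model, and no earlier growth condition shown to be necessary for every procedure.

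**What is new.** We find the minimax rate over the whole range of $(N,T)$. We prove that the condition in the last row is both necessary and sufficient, including its logarithm. In particular, for smooth enough densities $N$ may be any power of $T$. We also find the exact order of the worst-case fixed-$T$ identified set. All of these results are new even without censoring.

**Ideas used from elsewhere.** Pairing unbiased estimation of polynomials with moment-matching priors follows Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). The resolutions $1/T$ and $(T\log N)^{-1/2}$ appear for binomial mixtures in Tian, Kong and Valiant (2017) and Vinayak et al. (2019). The two 2026 papers in the table view the profile score as a rank statistic. Related higher-order corrections for other panel models are due to Dhaene and Weidner (2023), Beyhum et al. (2026) and Bonhomme et al. (2026). Selecting observations whose quantile is safely uncensored follows Chernozhukov and Hong (2002).

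## 2. Model and results

Fix $\tau\in(0,1)$, a dimension $p$, and $s>0$. Let $L\ge s+1$ be a constant that is sufficiently large in terms of $(\tau,p,s)$. Increasing $L$ only weakens the assumptions.

For $i\le N$ and $t\le T$ we observe $W_{it}=(X_{it},D_{it})$ and
$$Y_{it}=\max\{D_{it},\ \alpha_i+X_{it}'\beta+U_{it}\}.$$
Here $X_{it}\in\mathbb R^p$, and $D_{it}\in[-\infty,\infty)$ is the detection limit. Subjects are independent. We write $P_i$ for the law of $(W_{it},U_{it})$ and for expectation under it. These laws may differ freely across subjects.

For $s=k+\sigma$ with $k$ an integer and $0<\sigma\le1$, the $C^s$ norm is the maximum of the sup norms of the derivatives of order $0,\dots,k$ and the $\sigma$-Hölder constant of the $k$th derivative.

**(A1)** $|X_{it}|$, $|\alpha_i|$ and $|\beta|$ are at most $L$.

**(A2)** The conditional distribution function of $U$ satisfies $F_i(0\mid W)=\tau$. On $[-1/L,1/L]$ it has a derivative $f_i(\cdot\mid W)\ge1/L$ with $C^s$ norm at most $L$.

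**(A3)** Let $E_i=\{\alpha_i+X'\beta\ge D+1/L\}$, and define the symmetric matrix $H_i$ by $u'H_iu=\inf_aP_i[(X'u-a)^21_{E_i}]$. Then $N^{-1}\sum_iH_i\succeq I/L$.

Nothing is assumed about tails or about smoothness in $W$. Some subjects may be almost always censored. We consider two sampling schemes.

**(I)** For each $i$, the pairs $(W_{it},U_{it})$ are i.i.d. over $t$.

**(M)** For each $i$, they form a stationary sequence whose absolute regularity ($\beta$-mixing) coefficient at lag $k$ is at most $Le^{-k/L}$. Also $N\le T^L$.

Let $\mathcal P_{NT}$ be the class of models satisfying (A1)–(A3) and (I). Put
$$\nu=(NT)^{-1/2},\qquad \Lambda=\min\{T,\log(NT)\}.$$
The minimax error is
$$\mathcal R_{NT}=\inf\Big\{x:\ \inf_{\check\beta}\sup_{\mathcal P_{NT}}\mathbb P(|\check\beta-\beta|>x)\le\tfrac14\Big\},$$
where $\check\beta$ ranges over all estimators.

**Theorem 1 (minimax rate).** For all $N\ge1$ and $T\ge2$,
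$$\mathcal R_{NT}\asymp\nu+(T\Lambda)^{-(s+1)/2},$$
with constants depending only on $(\tau,p,s,L)$.

Consider a sequence of sizes $(N,T)$ with $T\to\infty$. Call an estimator *centred normal* if $\sqrt{NT}(\check\beta_1-\beta_1)/\varsigma\Rightarrow\mathcal N(0,1)$ along every sequence of models in $\mathcal P_{NT}$. The scale $\varsigma>0$ may depend on the model but must be uniformly bounded above.

**Theorem 2 (exact threshold).** A centred normal estimator exists if and only if
$$N=o\big(T^s(\log T)^{s+1}\big).\tag{1}$$

A *population* is a distribution of subject types $(\alpha_i,P_i)$ with a common $\beta$, satisfying (A1), (A2), (I) and $\mathbb EH_i\succeq2I/L$. Two populations are *$T$-equivalent* if the $T$ observations on a randomly drawn subject have the same law under both.

**Corollary 3 (identification).** The supremum of the distance between the slopes of two $T$-equivalent populations has order $T^{-s-1}$.

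The upper bounds come from an explicit procedure. To state its variance, let $\varphi(u)=\tau-1\{u\le0\}$, fix $0<\eta\le1/(4L^3)$, and let $h(y)=\min\{1,(y/\eta-1)_+\}$. Define
$$v_i^0(W)=h(\alpha_i+X'\beta-D),\qquad \lambda_i^0=h(P_iv_i^0),\qquad \mu_i^0=\frac{P_i[v_i^0f_i(0\mid W)X]}{P_i[v_i^0f_i(0\mid W)]},$$
with $0/0=0$. Set $\zeta_{it}=\lambda_i^0v_i^0(W_{it})(X_{it}-\mu_i^0)\varphi(U_{it})$ and
$$J=\frac1N\sum_i\lambda_i^0P_i\big[v_i^0f_i(0\mid W)(X-\mu_i^0)(X-\mu_i^0)'\big],$$
$$V=\frac1N\sum_i\sum_{k\in\mathbb Z}\mathbb E\,\zeta_{i0}\zeta_{ik}',\qquad \Sigma=J^{-1}VJ^{-1}.$$
Without censoring all weights equal one, and $\Sigma$ is the usual variance of fixed-effects quantile regression. With censoring, $\lambda_i^0v_i^0$ tends almost surely to Powell's indicator $1\{\alpha_i+X'\beta>D\}$ as $\eta\downarrow0$.

From now on, constants may also depend on $\eta$. Section 3 defines an estimator $\hat\beta$ and a statistic QRS for testing that the first $p_1$ coordinates, written $\beta_{(1)}$, vanish. Both use a tuning parameter $\omega$.

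**Theorem 4 (estimation and testing).** Assume (A1)–(A3), and either (I) or (M). There are $\kappa,C,T_0>0$ such that the following hold for $T\ge T_0$ and $\sqrt T\le\omega\le\kappa\sqrt{T\Lambda}$.

(a) $\mathbb P\{|\hat\beta-\beta|>C(\nu+\omega^{-s-1})\}\le1/4$.

(b) Suppose $T\to\infty$, $\omega^{-s-1}=o(\nu)$, and the eigenvalues of $V$ stay bounded away from zero, as they always do under (I). Then
$$\sqrt{NT}\,\Sigma^{-1/2}(\hat\beta-\beta)\Rightarrow\mathcal N(0,I).$$

(c) If in addition $N\to\infty$ and $\beta_{(1)}=O(\nu)$, then
$$\mathrm{QRS}=NT\,\hat\beta_{(1)}'\Sigma_{(11)}^{-1}\hat\beta_{(1)}+o_p(1),$$
where $\Sigma_{(11)}$ is the leading $p_1\times p_1$ block of $\Sigma$. Thus QRS is asymptotically $\chi^2_{p_1}$ under the null and has the local power of the Wald test with known variance.

With $\omega=\kappa\sqrt{T\Lambda}$, part (b) covers all of (1), including under (M). The simpler choice $\omega=\sqrt T$ requires no knowledge of $s$ or $\kappa$ and covers $N=o(T^s)$.

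The results require stationarity within subjects, so they do not cover deterministic time trends. We make no claim about computational efficiency or the size of the constants.

## 3. The procedure

If a subject's residual $R$ had known distribution function $\tau+G$, the ideal score would be $\varphi(G(R))$. We replace $\varphi$ by a polynomial $Q$ and estimate $Q(G(R))$ without bias from the subject's other observations. A polynomial of degree about $\omega$ leaves bias $\omega^{-s-1}$. It amplifies noise by $e^{C\omega^2/T}$, but only for the few residuals near the quantile.

**Blocks.** Under (I), each observation is a block of length $\ell=1$. Under (M), use as many blocks of length $\ell=\lceil\log^3T\rceil$ as fit, separated by discarded gaps of length $\lceil\log^2T\rceil$. The first $m=\lceil\sqrt{T\Lambda}/4\rceil$ blocks form the pilot sample. Call the remaining blocks $\mathcal T_1,\dots,\mathcal T_n$.

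**Pilot.** Let $\tilde P_i$ be the empirical law of subject $i$'s pilot observations, and let $\rho(u)=u\varphi(u)$. Following Powell (1986), let $(\tilde\alpha_1,\dots,\tilde\alpha_N,\tilde\beta)$ minimize
$$\sum_i\tilde P_i\,\rho\big(Y-\max\{D,a_i+X'b\}\big)\quad\text{over }|a_i|\le L,\ |b|\le L.$$
Put
$$v_i(W)=h(\tilde\alpha_i+X'\tilde\beta-D),\qquad\lambda_i=h(\tilde P_iv_i),\qquad I_i=[\tilde\alpha_i-\eta/2,\ \tilde\alpha_i+\eta/2].$$

**Polynomial.** Fix a kernel $K$ whose Fourier transform is real, smooth, even, supported in $[-1,1]$, and equal to one near zero. Let $S(z)=\tau-1+\int_{-\infty}^zK$. Let $Q(z)=\sum_kQ_kz^k$ be the Taylor polynomial at zero of $S(\omega z)$, of degree $d=\lceil5\omega\rceil$. Define
$$Q^\circ(z_1,\dots,z_{n-1})=\sum_{k=0}^dQ_k\binom{n-1}{k}^{-1}\sum_{|A|=k}\prod_{l\in A}z_l.$$
For independent arguments with common mean $z$, its expectation is $Q(z)$.

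**Scores.** Write $R_{it}=Y_{it}-X_{it}'b$ and $v_{it}=v_i(W_{it})$, and let
$$Z_{ij}(y)=\frac1\ell\sum_{t\in\mathcal T_j}v_{it}\big(1\{R_{it}\le y\}-\tau\big).$$
For $t\in\mathcal T_j$, set
$$\hat\varphi_{it}=\begin{cases}Q^\circ\big((Z_{il}(R_{it}))_{l\ne j}\big),&R_{it}\in I_i,\\ \varphi(R_{it}-\tilde\alpha_i),&R_{it}\notin I_i.\end{cases}$$
With sums over $t$ running through the $n$ main blocks, define
$$\hat\Psi_i(b)=\frac1{n\ell}\sum_tv_{it}X_{it}\hat\varphi_{it},\qquad\hat\Psi(b)=\frac1N\sum_i\lambda_i\hat\Psi_i(b).$$

**Estimator and test.** Let $\mathcal B=\{b:|b-\tilde\beta|\le\eta/(16L)\}$, $\delta=\nu/\log T$ and $\mathcal B_\delta=\mathcal B\cap\delta\mathbb Z^p$. Define
$$\hat\beta\in\arg\min_{b\in\mathcal B_\delta}|\hat\Psi(b)|,\qquad\hat V=\frac TN\sum_i\lambda_i^2\hat\Psi_i(\hat\beta)\hat\Psi_i(\hat\beta)',$$
$$\mathrm{QRS}=\min_{b\in\mathcal B_\delta,\ b_{(1)}=0}NT\,\hat\Psi(b)'\hat V^{-1}\hat\Psi(b).$$
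Minimizers are chosen measurably. Set $\mathrm{QRS}=\infty$ if the constraint set is empty or $\hat V$ is singular.

## 4. Proof of Theorem 4

Throughout, $T$ is large and $\kappa\le1/25$. Then
$$n\ell\ge T/2,\qquad d+1\le n/2,\qquad m\ge\tfrac14\max\{\sqrt T,\Lambda\}.$$
Limits are taken as $T\to\infty$ and are uniform over the models allowed. Put $q=\max\{p+2,1/s\}$ and $\gamma=1/q$, so that $\gamma\le\min\{s,1/3\}$. We write $\|\cdot\|_q$ for the $L^q$ norm and $(n)_k=n(n-1)\cdots(n-k+1)$.

### 4.1 Moment bounds

We use two standard facts under (M).

First, the joint law of $k$ blocks separated by gaps of length $g$ is within $kLe^{-g/L}$, in total variation, of the product of their laws (Yu, 1994). Summed over subjects, this is at most $NTLe^{-(\log T)^2/L}\to0$. We therefore treat each subject's blocks as i.i.d.

Second, for a bounded function $u$ of one observation,
$$\Big\|\frac1\ell\sum_{t\in\mathcal T_j}u_{it}-P_iu\Big\|_q\le C\|u\|_\infty\,\ell^{-1/2}.\tag{2}$$
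The constant depends only on $q$ and the mixing bound (Yokoyama, 1980; Rio, 2017, Chapter 2). Both facts are trivial under (I).

Call a function $g_A$ of independent variables indexed by $A$ *degenerate* if it has mean zero in each variable separately. For degenerate functions indexed by sets of size $k$,
$$\Big\|\sum_Ag_A\Big\|_q^2\le C^k\sum_A\|g_A\|_q^2.\tag{3}$$
To prove this, group the terms by their largest index $j$. The groups $\mathsf d_j$ are martingale differences, so the Burkholder and Minkowski inequalities give $\|\sum\mathsf d_j\|_q^2\le C\sum\|\mathsf d_j\|_q^2$. Condition on variable $j$, apply induction on $k$, and use Minkowski's inequality in $L^{q/2}$.

Consequently, for sets $A\subset\{1,\dots,n\}$ of size $k\le d+1$,
$$\Big\|\frac1{(n)_k}\sum_Ag_A\Big\|_q\le\frac{C^k\max_A\|g_A\|_q}{\sqrt{n^k\,k!}}.\tag{4}$$
The same holds with $n-1$ in place of $n$. Finally, Cauchy–Schwarz gives
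$$\sum_{k\ge0}x^k/\sqrt{k!}\le\sqrt2\,e^{x^2}.\tag{5}$$

### 4.2 The polynomial

**Lemma 5.** For $|z|\le1$ and $1\le k\le d$,
$$|Q(z)-\varphi(z)|\le\frac C{(1+\omega|z|)^2},\qquad|Q^{(k)}(z)|\le\frac{(C\omega)^k}{(1+\omega|z|)^2}.\tag{6}$$
If $\mathcal I$ is an interval with $[-c,c]\subset\mathcal I\subset[-1,1]$, then
$$\Big|\int_{\mathcal I}(Q-\varphi)M\Big|\le C_c\|M\|_{C^s(\mathcal I)}\,\omega^{-s-1}.\tag{7}$$

*Proof.* For $k\ge1$, Fourier inversion gives $|S^{(k)}|\le C$. Two integrations by parts give $|S^{(k)}(z)|\le Ck^2(1+|z|)^{-2}$. The function $S-\varphi$ decays faster than any power. All its moments vanish, because
$$\int z^j(S-\varphi)=-\frac1{j+1}\int z^{j+1}K=0\qquad(j\ge0).$$

Use Taylor's theorem, the bound $\omega^j/j!\le e^{2\omega}2^{-j}$, and $d\ge5\omega$. For $0\le k\le d$ and $|z|\le1$ they give
$$|Q^{(k)}(z)-\omega^kS^{(k)}(\omega z)|\le\frac{C\omega^{d+1}}{(d+1-k)!}\le C(2\omega)^ke^{-\omega}.$$
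This proves (6), and it lets us replace $Q(z)$ by $S(\omega z)$ in (7).

Normalize $\|M\|_{C^s}=1$. Let $M_0$ be the Taylor polynomial of $M$ at zero of degree $\lceil s\rceil-1$, so $|M-M_0|\le C|z|^s$. By the vanishing moments, the integral equals
$$\int_{\mathcal I}(S-\varphi)(\omega z)\,(M-M_0)(z)\,dz-\int_{\mathbb R\setminus\mathcal I}(S-\varphi)(\omega z)\,M_0(z)\,dz.$$
The first term is $O(\omega^{-s-1})$ by scaling, and the second by rapid decay. ∎

### 4.3 The pilot

Call subject $i$ *$\epsilon$-accurate* if
$$|\tilde\alpha_i-\alpha_i|+|\lambda_i-\lambda_i^0|+\|v_i-v_i^0\|_\infty\le\epsilon\quad\text{and}\quad\min\{P_iv_i,P_iv_i^0\}\ge\eta/2.$$
Call it *$\epsilon$-bad* if it is not $\epsilon$-accurate and $\lambda_i+\lambda_i^0>0$.

**Lemma 6.** For each $\epsilon>0$ there is $c_\epsilon>0$ such that, with probability tending to one, $|\tilde\beta-\beta|\le\epsilon$ and at most $Ne^{-c_\epsilon m}$ subjects are $\epsilon$-bad.

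*Proof.* Write $y_1=a+X'b$, $y_0=\alpha_i+X'\beta$, and
$$\mathcal L_i(a,b)=\rho(Y-D\vee y_1)-\rho(Y-D\vee y_0).$$
Its conditional mean given $W$ is
$$\int_{D\vee y_0}^{D\vee y_1}\{F_i(y-y_0\mid W)-\tau\}\,dy\ \ge\ c\,(D\vee y_1-D\vee y_0)^2.$$
The inequality uses (A2), monotonicity of $F_i$, and boundedness of $y_1-y_0$. If the upper limit is the larger, we use $D\vee y_0\ge y_0$. If it is the smaller, then $D\vee y_0=y_0$.

When $y_0\vee y_1\ge D+\eta$, we have $|D\vee y_1-D\vee y_0|\ge\min\{\eta,|y_1-y_0|\}$. Hence
$$P_i\mathcal L_i(a,b)\ge c\,P_i\big[(y_1-y_0)^21\{y_0\vee y_1\ge D+\eta\}\big].\tag{8}$$

Define
$$e_i=\sup_{|a|,|b|\le L}\Big\{|(\tilde P_i-P_i)\mathcal L_i(a,b)|+|(\tilde P_i-P_i)h(a+X'b-D)|\Big\}.$$
Both classes are bounded and uniformly Lipschitz in $(a,b)$. Fix a small $x>0$. A finite net and Hoeffding's inequality for the $m$ blocks give $\mathbb P(e_i>x)\le C_xe^{-2c_xm}$. By Markov's inequality, with probability tending to one, at most $Ne^{-c_xm}$ subjects have $e_i>x$. Work on this event, where $N^{-1}\sum e_i\le2x$.

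Minimization gives $N^{-1}\sum P_i\mathcal L_i(\tilde\alpha_i,\tilde\beta)\le2x$. By (8) and (A3), $|\tilde\beta-\beta|\le Cx^{1/2}$.

Now let $e_i\le x$. Since $\tilde\alpha_i$ minimizes the subject's own loss at $\tilde\beta$,
$$P_i\mathcal L_i(\tilde\alpha_i,\tilde\beta)\le\tilde P_i\mathcal L_i(\alpha_i,\tilde\beta)+x\le Cx^{1/2}.$$
If $\lambda_i+\lambda_i^0>0$, then $\max\{P_iv_i,P_iv_i^0\}\ge\eta-x$. The event in (8) therefore has probability at least $\eta-x$, which gives $|\tilde\alpha_i-\alpha_i|\le Cx^{1/4}$. Since $h$ is Lipschitz, the subject is $\epsilon$-accurate once $x$ is small enough. ∎

Take $\epsilon_0=\eta/(32L)$ and $c_0=c_{\epsilon_0}$. From here on, condition on a pilot sample for which the conclusion of Lemma 6 holds at $\epsilon_0$. Expectations and norms are conditional on it. The main blocks remain independent. Let $\mathcal G$ be the set of $\epsilon_0$-accurate subjects.

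The set $\mathcal B$ contains a ball of fixed radius around $\beta$, and $L|b-\beta|\le\eta/8$ on $\mathcal B$.

### 4.4 One subject

Fix $b\in\mathcal B$ and a subject, whose index we often omit. Put $G(y)=\mathbb EZ_j(y)\in[-1,1]$ and $\bar Z_j=Z_j-G$.

Suppose $i\in\mathcal G$. If $v(W)>0$, then $D-X'b<\tilde\alpha_i-\eta/2$. So every censored residual with positive weight lies below $I_i$, and for $y\in I_i$,
$$G(y)=P_i\big[v\,\{F_i(y-\alpha_i+X'(b-\beta)\mid W)-\tau\}\big].$$
The argument of $F_i$ lies in $[-\eta,\eta]$. By (A2), $G'\ge\eta/(2L)$ on $I_i$, and $G'$ has bounded $C^s$ norm. Moreover $G$ has a unique zero $a=a(b)$ in $I_i$, with $|a-\alpha_i|\le L|b-\beta|$. This zero is at least $\eta/4$ from the endpoints, so $\mathcal I=G(I_i)$ contains a fixed interval $[-c,c]$.

Define $M$ on $\mathcal I$ by
$$M(G(y))=P_i\big[vXf_i(y-\alpha_i+X'(b-\beta)\mid W)\big]\big/G'(y).$$
The quotient and inverse function rules give $\|M\|_{C^s(\mathcal I)}\le C$. Set
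$$\mu_i(b)=M(0),\qquad\Psi_i(b)=P_i[vX\varphi(R-a)],\qquad f_b=f_i(a-\alpha_i+X'(b-\beta)\mid W).$$
Implicit differentiation gives $\nabla a=-\mu_i(b)$. Therefore
$$\Psi_i(\beta)=0,\qquad-\nabla\Psi_i(b)=J_i(b):=P_i\big[vf_b(X-\mu_i(b))(X-\mu_i(b))'\big].\tag{9}$$
By (A2),
$$|\mu_i(b)-\mu_i(\beta)|+|J_i(b)-J_i(\beta)|\le C|b-\beta|^\gamma.\tag{10}$$
Finally, let $\xi_i=(n\ell)^{-1}\sum_tv_{it}(X_{it}-\mu_i(\beta))\varphi(U_{it})$, which has mean zero.

**Lemma 7.** There is a constant $C_1$, independent of $\kappa$, such that the following hold with $\mathcal E=\exp(C_1\omega^2/T)$, for every $b\in\mathcal B$.

(i) Every subject satisfies $\|\hat\Psi_i(b)\|_q\le C\mathcal E$.

(ii) For $i\in\mathcal G$,
$$\hat\Psi_i(b)=\Psi_i(b)+\xi_i+B_i(b)+\Delta_i(b),$$
where $B_i(b)$ is nonrandom, $\mathbb E\Delta_i(b)=0$, and
$$|B_i(b)|\le C\omega^{-s-1},\qquad\|\Delta_i(b)\|_q\le Cn^{-1/2}\big(\omega^{-\gamma}\mathcal E+|b-\beta|^\gamma\big).$$

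*Proof.* Write $\bar Z_A=\prod_{l\in A}\bar Z_l$. Substituting $Z_l=G+\bar Z_l$ in the definition of $Q^\circ$ gives the exact identity
$$Q^\circ\big((Z_l(y))_{l\ne j}\big)=\sum_{k=0}^d\frac{Q^{(k)}(G(y))}{(n-1)_k}\sum_{|A|=k,\ j\notin A}\bar Z_A(y).\tag{11}$$
By (2) and independence, $\|\bar Z_A(y)\|_q\le C^k\ell^{-k/2}$. Condition on block $j$ and apply (4), (6) and (5) to (11). This gives
$$\|\hat\varphi_{it}\|_q\le C\sum_k(C\omega/\sqrt T)^k/\sqrt{k!}\le C\mathcal E,$$
which proves (i).

For (ii), let $\sigma_j$ be the vector measure on $I_i$ with mass $v_tX_t/\ell$ at each $R_t\in I_i$, $t\in\mathcal T_j$. Its mean is $\sigma(dy)=M(G(y))\,dG(y)$. Since $v^q\le v$, any function $u$ satisfies
$$\big\|vXu(G(R))1\{R\in I_i\}\big\|_q\le L\Big(\int_{-1}^1|u|^q\Big)^{1/q}.\tag{12}$$

Inside $I_i$ we have $\varphi(G(R))=\varphi(R-a)$. Outside it, $\varphi(R-\tilde\alpha_i)=\varphi(R-a)$. Thus (11) gives
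$$\hat\Psi_i(b)=\frac1{n\ell}\sum_tv_tX_t\varphi(R_t-a)+\Gamma_0+\sum_{k=1}^d(\Gamma_k+\Gamma_k^*),$$
where
$$\Gamma_0=\frac1n\sum_j\int(Q-\varphi)(G)\,d\sigma_j,\qquad \Gamma_k=\frac1{(n)_k}\sum_{|A|=k}\int Q^{(k)}(G)\,\bar Z_A\,d\sigma,$$
$$\Gamma_k^*=\frac1{(n)_{k+1}}\sum_{|A|=k+1}\ \sum_{j\in A}\int Q^{(k)}(G)\,\bar Z_{A\setminus\{j\}}\,d(\sigma_j-\sigma).$$
For $k\ge1$, the summands indexed by $A$ are degenerate. In particular $\Gamma_k$ and $\Gamma_k^*$ have mean zero. Put
$$x_k=n^{-1/2}\omega^{-\gamma}(C\omega/\sqrt T)^k/\sqrt{k!}.$$

*The term $\Gamma_0$.* Its mean is $B_i(b):=\int_{\mathcal I}(Q-\varphi)M$, which is $O(\omega^{-s-1})$ by (7). By (3), (6) and (12),
$$\|\Gamma_0-B_i(b)\|_q\le Cn^{-1/2}\omega^{-\gamma}.$$

*The terms $\Gamma_k^*$.* Condition on block $j$ and use (6) and (12). Each integral against $\sigma_j$ has $L^q$ norm at most $C^k\ell^{-k/2}\omega^{k-\gamma}$. The integral against $\sigma$ is its conditional expectation given the other blocks, so it obeys the same bound. By (4), $\|\Gamma_k^*\|_q\le x_k$.

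*The terms $\Gamma_k$.* Here we need cancellation in the integral of $Q^{(k)}$. Write the summand as $\int_{\mathcal I}Q^{(k)}(z)\Pi_A(z)\,dz$, where $\Pi_A(z)=M(z)\bar Z_A(G^{-1}(z))$. Minkowski's inequality and the density bound give $\|\bar Z_l(y)-\bar Z_l(a)\|_q\le C|y-a|^\gamma$. Telescoping the product and using independence,
$$\|\Pi_A(z)-\Pi_A(0)\|_q\le C^k\ell^{-(k-1)/2}|z|^\gamma,\qquad\|\Pi_A(0)\|_q\le C^k\ell^{-k/2}.$$
By (6),
$$\int_{\mathcal I}|Q^{(k)}(z)|\,|z|^\gamma dz\le C^k\omega^{k-1-\gamma},\qquad\Big|\int_{\mathcal I}Q^{(k)}-1\{k=1\}\Big|\le C^k\omega^{k-3}.$$
The second bound comes from evaluating $Q^{(k-1)}$ at the endpoints of $\mathcal I$, which are bounded away from zero.

Each summand therefore differs from $1\{k=1\}\Pi_A(0)$ by a degenerate function of norm at most $C^k\ell^{-(k-1)/2}\omega^{k-1-\gamma}$. By (4) and $\omega\ge\sqrt T$,
$$\Big\|\Gamma_k-1\{k=1\}\,\mu_i(b)\,\frac1n\sum_jZ_j(a)\Big\|_q\le x_k.$$

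*The linear term.* By (5), $\sum_kx_k\le Cn^{-1/2}\omega^{-\gamma}\mathcal E$ for $C_1$ large enough. Up to a centred error of this size, $\hat\Psi_i(b)-B_i(b)$ therefore equals
$$\Xi(b)=\frac1{n\ell}\sum_tv_t(X_t-\mu_i(b))\varphi(R_t-a).$$
We have $\mathbb E\Xi(b)=\Psi_i(b)$ and $\Xi(\beta)=\xi_i$. When $v_t>0$, the values $\varphi(R_t-a)$ and $\varphi(U_t)$ can differ only if $|U_t|\le2L|b-\beta|$. With (10), this shows that the summands of $\Xi(b)-\Xi(\beta)$ have $L^q$ norm at most $C|b-\beta|^\gamma$. Applying (3) across blocks,
$$\|\Xi(b)-\Psi_i(b)-\xi_i\|_q\le Cn^{-1/2}|b-\beta|^\gamma.\qquad∎$$

### 4.5 Averaging over subjects

Put $r=\nu+\omega^{-s-1}$ and $\theta=2C_1\kappa^2$. Choose $\kappa$ so small that $\theta(s+1)\le\gamma/2$ and $16C_1\kappa^2\le c_0$. Since $\Lambda\le4m$ and $\Lambda\le\log(NT)$,
$$\mathcal E\le e^{c_0m/4},\qquad\omega^{-\gamma}\mathcal E\le\omega^{-\gamma}\nu^{-\theta}\le\omega^{-\gamma/2}(r/\nu)^\theta.\tag{13}$$

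Let $\Psi=N^{-1}\sum_{\mathcal G}\lambda_i\Psi_i$ and $\xi=N^{-1}\sum_{\mathcal G}\lambda_i\xi_i$. By (2), $\mathbb E|\xi|^2\le C\nu^2$.

Subjects outside $\mathcal G$ have $\lambda_i=0$ or are $\epsilon_0$-bad. By Lemma 7(i) and (13), the contribution of the bad subjects to $\hat\Psi(b)$ has mean $O(e^{-3c_0m/4})$. Its centred part has $L^q$ norm $O(N^{-1/2}e^{-c_0m/4})$. These exponentials are smaller than any power of $1/T$.

Lemma 7(ii), together with (3) across subjects, now gives
$$\hat\Psi(b)=\Psi(b)+\xi+O(\omega^{-s-1})+\Delta(b),$$
$$\|\Delta(b)\|_q\le C\sqrt\ell\,\nu\,\big\{\omega^{-\gamma/2}(r/\nu)^\theta+|b-\beta|^\gamma\big\}.$$

Since $\delta\le r$, comparison with an integral gives
$$\sum_{b\in\delta\mathbb Z^p}(r+|b-\beta|)^{-u}\le C\delta^{-p}r^{p-u}\qquad\text{for }u\in\{q-1,q\}.$$
Bounding a maximum by a sum,
$$\mathbb E\max_{b\in\mathcal B_\delta}\frac{|\Delta(b)|^q}{(r+|b-\beta|)^q}\le C\ell^{q/2}(\log T)^p\,(\nu/r)^{q-p}\big\{\omega^{-1/2}(r/\nu)^{\theta q}+r\big\}.$$
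This tends to zero, because $\theta q\le1/2\le q-p$, $\omega\ge\sqrt T$ and $r\le2T^{-1/2}$. Hence, uniformly on $\mathcal B_\delta$,
$$|\hat\Psi(b)-\Psi(b)-\xi|\le C\omega^{-s-1}+o_p(1)\,(r+|b-\beta|).\tag{14}$$

Next we bound the Jacobian from below. On $E_i$ we have $v_i^0=1$. If $\lambda_i^0<1$, then $P_i(E_i)<2\eta$, so $H_i\preceq2\eta L^2I\preceq I/(2L)$. By (A3),
$$N^{-1}\sum_{i:\lambda_i^0=1}H_i\succeq I/(2L).\tag{15}$$
This gives $J\succeq cI$, and also $V\succeq cI$ under (I).

A subject with $\lambda_i^0=1$ is either $\epsilon_0$-bad or belongs to $\mathcal G$. In the latter case $\lambda_iJ_i(b)\succeq(1-\epsilon_0)^2H_i/L$. The bad subjects form a vanishing fraction, so (9) and (15) give $cI\preceq-\nabla\Psi\preceq CI$ on $\mathcal B$. Since $\Psi(\beta)=0$, (14) implies that, with probability tending to one,
$$c|b-\beta|-|\xi|-Cr\ \le\ |\hat\Psi(b)|\ \le\ C|b-\beta|+|\xi|+Cr\qquad(b\in\mathcal B_\delta).\tag{16}$$

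### 4.6 Conclusion of the proof

**Part (a).** Compare $\hat\beta$ with a grid point nearest to $\beta$. By (16), $|\hat\beta-\beta|\le C(|\xi|+r)$ with probability tending to one. Chebyshev's inequality proves (a). It also gives $\hat\beta-\beta=O_p(r)$.

**Part (b).** Now $r/\nu\to1$. Since $\omega\le T$, we also have $N\le T^{2s+1}$ eventually, so $n\ell/T\to1$. Put
$$\xi_i^0=(n\ell)^{-1}\sum_t\zeta_{it},\qquad\xi^0=N^{-1}\sum_i\xi_i^0.$$

Apply Lemma 6 with an arbitrary $\epsilon<\epsilon_0$. For an $\epsilon$-accurate subject, $\lambda_i$, $v_i$ and $\mu_i(\beta)$ are within $C\epsilon$ of $\lambda_i^0$, $v_i^0$ and $\mu_i^0$. The other subjects have $\lambda_i=\lambda_i^0=0$ or belong to a vanishing fraction. Using (2) and letting $\epsilon\downarrow0$,
$$\nabla\Psi(\beta)+J=o_p(1),\qquad\frac TN\sum_i\mathbb E\big|1_{\mathcal G}(i)\lambda_i\xi_i-\xi_i^0\big|^2=o_p(1).\tag{17}$$
The differences in (17) are centred and independent given the pilot, so $\xi-\xi^0=o_p(\nu)$.

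Let $\beta^*=\beta+J^{-1}\xi^0$. By (10), (14) and (17), for each fixed $C'$,
$$\hat\Psi(b)=J(\beta^*-b)+o_p(\nu)\quad\text{uniformly over }b\in\mathcal B_\delta\text{ with }|b-\beta|\le C'\nu.\tag{18}$$
A grid point nearest to $\beta^*$ has $\hat\Psi=o_p(\nu)$, because $\delta=o(\nu)$. Hence $\hat\beta=\beta^*+o_p(\nu)$.

Finally, $\xi^0/\nu$ is a sum of independent centred block contributions, each bounded by $C\ell\nu\to0$. Its covariance is $V+o(1)$, since the autocovariances of $\zeta_{it}$ decay geometrically. The Lindeberg theorem proves (b).

**Part (c).** We first show that $\hat V-V=o_p(1)$. There are $O(\log^pT)$ grid points within $C'\nu$ of $\beta$. At each of them,
$$\frac TN\sum_{i\in\mathcal G}|\Psi_i(b)+B_i(b)|^2=O(T\nu^2)=O(1/N).$$
By Lemma 7 and (13),
$$\frac TN\,\mathbb E\Big[\sum_{i\in\mathcal G}|\Delta_i(b)|^2+\sum_{i\notin\mathcal G}\lambda_i^2|\hat\Psi_i(b)|^2\Big]=O\big(\ell\omega^{-\gamma}+\ell\nu^{2\gamma}+Te^{-c_0m/2}\big).$$
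The last bound still tends to zero when summed over these grid points. With (17), we obtain
$$\frac TN\sum_i|\lambda_i\hat\Psi_i(\hat\beta)-\xi_i^0|^2=o_p(1).$$
The vectors $\sqrt T\xi_i^0$ are independent and have bounded $q$th moments, with $q>2$. The weak law of large numbers and Cauchy–Schwarz now give $\hat V-V=o_p(1)$.

Since $\beta_{(1)}=O(\nu)$, the constraint set contains a point within $O(\nu)$ of $\beta$. By (16), the constrained minimizer is within $O_p(\nu)$ of $\beta$. So (18) and $\delta=o(\nu)$ give
$$\mathrm{QRS}=NT\min_{b\in\mathbb R^p,\ b_{(1)}=0}(\beta^*-b)'\Sigma^{-1}(\beta^*-b)+o_p(1)=NT\,\beta_{(1)}^{*\prime}\Sigma_{(11)}^{-1}\beta_{(1)}^*+o_p(1).$$
Replacing $\beta^*$ by $\hat\beta$ completes the proof. ∎

## 5. Lower bounds

A ripple of frequency $\Omega$ and height $\Omega^{-s}$ in a density is compatible with (A2). It moves the quantile by an amount of order $\Omega^{-s-1}$, in a direction set by its phase. We choose random subject effects that hide the phase.

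Throughout this section, the $X_{it}$ are i.i.d. uniform on $\{0,1\}^p$ and independent of the subject effects. We take $\beta=(\beta_1,0,\dots,0)'$ and $D=-\infty$, so $H_i=I/4$. We write $X_1$ for the first coordinate of $X$. The bounds also hold for any constant detection limit $D\le-4$, because $H_i$ is unchanged and censoring cannot increase total variation distance.

**Proposition 8 (exact non-identification).** Let $T\ge1$, $\Omega=\pi(T+1)$ and $\varepsilon=\Omega^{-s-1}/2$. There is a family of mutually $T$-equivalent populations in which $\beta_1$ takes every value in $[-\varepsilon,\varepsilon]$.

*Proof.* Let $\alpha$ be the sum of $T+1$ independent uniform variables on $[-\pi/\Omega,\pi/\Omega]$, so $|\alpha|\le1$. Its characteristic function is $\{\sin(\pi x/\Omega)/(\pi x/\Omega)\}^{T+1}$, which has a zero of order $T+1$ at each nonzero multiple of $\Omega$. This classical property of B-splines (Schoenberg, 1946) gives
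$$\mathbb E[\alpha^je^{\mathrm ik\Omega\alpha}]=0\qquad(0\le j\le T,\ k\in\mathbb Z\setminus\{0\}).\tag{19}$$

Let $f_0=\min\{\tau,1-\tau\}/7$ and $F_0(y)=\min\{1,(\tau+f_0y)_+\}$. Let $\chi$ equal one on $[-3,3]$, vanish outside $[-7,7]$, and be linear in between. Given $|\beta_1|\le\varepsilon$, choose a phase $\psi$ with
$$\beta_1+\varepsilon\cos(\Omega\beta_1+\psi)=0.$$
Give $Y$ the conditional distribution function
$$F(y\mid X,\alpha)=F_0(y)+f_0\chi(y)\big\{-\alpha+\varepsilon X_1\cos(\Omega(y-\alpha)+\psi)\big\}.$$
On $[-7,7]$ its derivative is at least $f_0\{1-(1+\varepsilon)/4-\varepsilon\Omega\}\ge0$, and elsewhere it equals $F_0$. So it is a distribution function.

For $|u|\le1$, the conditional distribution function of $U=Y-\alpha-\beta_1X_1$ is
$$\tau+f_0u+f_0X_1\big\{\beta_1+\varepsilon\cos(\Omega(u+\beta_1)+\psi)\big\}.$$
It equals $\tau$ at zero. Its density is at least $f_0/2$ and has $C^s$ norm bounded independently of $T$. Thus (A1) and (A2) hold.

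Given $\alpha$ and the covariates, the joint density of the $T$ responses is a product of $T$ factors. Each factor is a linear combination of $1$, $\alpha$ and $e^{\pm\mathrm i(\Omega\alpha-\psi)}$, with coefficients free of $\alpha$ and $\psi$. The product is therefore a combination of terms $\alpha^je^{\mathrm ik(\Omega\alpha-\psi)}$ with $j\le T$. By (19), averaging over $\alpha$ removes every term with $k\ne0$. What remains does not depend on $\psi$, and hence not on $\beta_1$. ∎

**Proposition 9.** For all large $T$ and all $N$, there are two priors on $\mathcal P_{NT}$, under which $\beta_1$ equals constants $\beta^+$ and $\beta^-$ respectively, such that
$$\beta^+-\beta^-\ge c\,(T\Lambda)^{-(s+1)/2}$$
and the two laws of the data are within $C/T$ in total variation.

*Proof.* If $\Lambda=T$, use Proposition 8. Otherwise $\Lambda=\log(NT)<T$, and we perturb the Gaussian random-intercept model.

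Let $\phi$ be the standard normal density and $z_\tau$ its $\tau$-quantile. Choose $\Omega\in[2\sqrt{T\Lambda},\,2\sqrt{T\Lambda}+C]$ with $\cos(\Omega z_\tau)=1$. Let the $\alpha_i$ be i.i.d. $\mathcal N(0,1/T)$. Set $Y=\alpha+e-z_\tau$, where $e$ has conditional density
$$\phi(e)\{1\pm\Omega^{-s}X_1\sin(\Omega e)\}.$$
These densities integrate to one and have bounded $C^s$ norms. For large $T$ they lie between $\phi/2$ and $3\phi/2$. Integration by parts gives
$$\int_{-\infty}^{z_\tau}\phi(e)\sin(\Omega e)\,de=-\phi(z_\tau)/\Omega+O(\Omega^{-2}).$$
Hence the conditional $\tau$-quantile of $e$ is $z_\tau+\beta^\pm X_1$, with $\pm\beta^\pm\asymp\Omega^{-s-1}$. Condition (A2) holds for $U=e-z_\tau-\beta^\pm X_1$.

Fix one subject and its covariates, and put $y_t=Y_t+z_\tau$. Expand
$$\prod_{t=1}^T\{1+\Omega^{-s}X_{t1}\sin(\Omega y_t-x)\}=\sum_kA_k(y)e^{\mathrm ikx}.$$
The left side is nonnegative for all $x$, so $|A_k|\le A_0$. Changing the sign of the ripple amounts to replacing $x$ by $x+\pi$.

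Let $p_0$ be the density of $y$ in the unperturbed Gaussian model. The two mixture densities are
$$p_\pm(y)=p_0(y)\sum_k(\pm1)^kA_k(y)\,\mathbb E_0[e^{\mathrm ik\Omega\alpha}\mid y].$$
In the unperturbed model, $\alpha$ given $y$ is normal with variance $1/(2T)$. The conditional expectation therefore has modulus $e^{-k^2\Omega^2/(4T)}\le(NT)^{-k^2}$. It follows that
$$p_\pm=p_0A_0\{1+O(1/(NT))\}\quad\text{uniformly in }y.$$
The total variation distance is thus $O(1/(NT))$ for one subject and $O(1/T)$ for all $N$.

Finally, condition both priors on $\max_i|\alpha_i|\le2$, so that (A1) holds. The excluded event has probability at most $2Ne^{-2T}\le2/T$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** For large $T$, the upper bound is Theorem 4(a) with $\omega=\kappa\sqrt{T\Lambda}$.

For the lower bound, suppose two priors have slopes a distance $x$ apart and give data laws within total variation $1/4$. Then $\mathcal R_{NT}\ge x/2$: the error probabilities of any test between them sum to at least $3/4$. Proposition 9 thus gives $\mathcal R_{NT}\ge c(T\Lambda)^{-(s+1)/2}$.

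Next take the design of Section 5, $\alpha_i=0$, errors $\mathcal N(-z_\tau,1)$, and $\beta_1\in\{0,\nu/2\}$. The Kullback–Leibler divergence is at most $1/8$, so Pinsker's inequality bounds the total variation distance by $1/4$. Hence $\mathcal R_{NT}\ge\nu/4$.

For bounded $T\ge2$, the claimed rate lies between positive constants. So does $\mathcal R_{NT}$, by Proposition 8 and $|\beta|\le L$. ∎

**Proof of Theorem 2.** Condition (1) is equivalent to
$$(T\Lambda)^{-(s+1)/2}=o(\nu).\tag{20}$$
Indeed, (20) says that $N=o(T^s\Lambda^{s+1})$. Either condition forces $N\le T^{2s+1}$ eventually, and then $\Lambda\asymp\log T$.

If (20) holds, Theorem 4(b) with $\omega=\kappa\sqrt{T\Lambda}$ provides a centred normal estimator.

If (20) fails, the priors of Proposition 9 satisfy $\beta^+-\beta^-\ge c\nu$ along a subsequence. Suppose $\check\beta$ is centred normal. Convergence along every sequence of models implies that its normal approximation holds uniformly over $\mathcal P_{NT}$, in Kolmogorov distance. The event $\{\check\beta_1\le\beta^+\}$ then has probability tending to $1/2$ under the first prior. Under the second, its probability has lower limit strictly above $1/2$, because $\varsigma$ is bounded. This contradicts the total variation bound $C/T$. ∎

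**Proof of Corollary 3.** The lower bound is Proposition 8. For the upper bound, the case $T=1$ follows from (A1), so fix $T\ge2$ and two $T$-equivalent populations. Draw $N$ subjects and let $N\to\infty$. Under either population, (A3) holds with probability tending to one, and $\Lambda=T$ eventually.

By Theorem 1, a single estimator is within $CT^{-s-1}$ of the population's slope with probability at least $3/4-o(1)$, under each population. The data have the same law under both, so the two events intersect. The slopes therefore differ by at most $2CT^{-s-1}$. ∎

## References

Arellano, M., Higgins, A. and Weidner, M. (2026). Quantile methods in large panels with fixed effects. arXiv:2610.38665.

Beyhum, J., Dhaene, G., Pakel, C. and Weidner, M. (2026). Approximate operator inversion for average effects in nonlinear panel models. arXiv:2605.05037.

Bonhomme, S., Jochmans, K., Newey, W. K. and Weidner, M. (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.

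Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* 39, 1012–1041.

Chernozhukov, V. and Hong, H. (2002). Three-step censored quantile regression and extramarital affairs. *J. Amer. Statist. Assoc.* 97, 872–882.

Chiang, H. D. and Wu, W. B. (2026). Bias correction and inference for panel quantile regression. arXiv:2610.36443.

Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. arXiv:2301.13736.

Galvao, A. F., Gu, J. and Volgushev, S. (2020). On the unbiased asymptotic normality of quantile regression with fixed effects. *J. Econometrics* 218, 178–215.

Galvao, A. F. and Kato, K. (2016). Smoothed quantile regression for panel data. *J. Econometrics* 193, 92–112.

Galvao, A. F., Lamarche, C. and Lima, L. R. (2013). Estimation of censored quantile regression for panel data with fixed effects. *J. Amer. Statist. Assoc.* 108, 1075–1089.

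Honoré, B. E. (1992). Trimmed LAD and least squares estimation of truncated and censored regression models with fixed effects. *Econometrica* 60, 533–565.

Kato, K., Galvao, A. F. and Montes-Rojas, G. V. (2012). Asymptotics for panel quantile regression models with individual effects. *J. Econometrics* 170, 76–91.

Khan, S. and Tamer, E. (2026). Identification in linear quantile panel models. arXiv:2609.10925.

Koenker, R. (2004). Quantile regression for longitudinal data. *J. Multivariate Anal.* 91, 74–89.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 221–253.

Powell, J. L. (1986). Censored regression quantiles. *J. Econometrics* 32, 143–155.

Rio, E. (2017). *Asymptotic Theory of Weakly Dependent Random Processes.* Springer.

Rosen, A. M. (2012). Set identification via quantile restrictions in short panels. *J. Econometrics* 166, 127–137.

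Schoenberg, I. J. (1946). Contributions to the problem of approximation of equidistant data by analytic functions. *Quart. Appl. Math.* 4, 45–99.

Tian, K., Kong, W. and Valiant, G. (2017). Learning populations of parameters. *NeurIPS* 30.

Vinayak, R. K., Kong, W., Valiant, G. and Kakade, S. (2019). Maximum likelihood estimation for learning populations of parameters. *ICML*.

Wang, H. J. and Fygenson, M. (2009). Inference for censored quantile regression models in longitudinal studies. *Ann. Statist.* 37, 756–781.

Yokoyama, R. (1980). Moment bounds for stationary mixing sequences. *Z. Wahrsch. Verw. Gebiete* 52, 45–57.

Yu, B. (1994). Rates of convergence for empirical processes of stationary mixing sequences. *Ann. Probab.* 22, 94–116.
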